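\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathfrak H}
\newcommand{\qq}{\mathfrak q}
\newcommand{\QQ}{\mathfrak Q}
\newcommand{\KK}{\mathfrak K}
\newcommand{\ph}{\varphi}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\begin{document}

\title{The case of indefinite subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

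The purpose of this paper is to remove the positivity hypothesis from the Kudla--Millson theory of geometric theta series. For a quadratic space of signature $(p,q)$, we show that the totally geodesic cycles attached to subspaces of any signature $(r,s)$ have a modular generating series. The series has the usual weight $\frac12(p+q)$, but it is a Dolbeault class on the indefinite Siegel space $\Sp_{2n}(\R)/\UU(r,s)$, $n=r+s$, rather than a holomorphic function. Unlike the classical lifts, the new lifts detect all of the homology of a compact arithmetic quotient. We end with a Hodge type theorem: in a stable range, the cycles coming from subgroups $\SO(a,b)$ span the whole space of classes that their Hodge type allows.

\subsection{Geometric theta series}
Let $V$ be a quadratic space of dimension $m$ over a totally real field $F$, of signature $(p,q)$ at one real place and positive definite at the others. Let $D$ be the space of negative $q$-planes at the first place, and let $M=\Gamma\backslash D$ for a torsion free congruence subgroup $\Gamma\subset\SO_0(p,q)$.

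A positive subspace $U\subset V$ of dimension $n$ gives a cycle of codimension $nq$ in $M$. Kudla and Millson \cite{KM1,KM3} proved that the classes of these cycles are the Fourier coefficients of a holomorphic Siegel modular form of weight $\frac m2$. Integrating their theta form over a chain with boundary yields the indefinite theta series of Zwegers \cite{Zw} and of Alexandrov, Banerjee, Manschot and Pioline \cite{ABMP}. In their treatment of the $N$-gon, Funke and Kudla \cite{FK} identified the coefficients of such series with linking numbers. Two families of subspaces of $D$ occur in their work: the spaces $D_x$ for positive vectors $x$, and the spaces $D'_y$ for negative vectors $y$.

These are the two extreme cases of one construction. A subspace $U$ of signature $(r,s)$ gives totally geodesic subspaces
\begin{equation}\label{two-cycles}
D(U^\perp)\ \subset\ D(U)\times D(U^\perp)\ \subset\ D .
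\end{equation}
The second is the cycle used by Millson and Raghunathan \cite{MR} to construct cohomology classes; see also Tong and Wang \cite{TW}. For $rs>0$ neither is covered by \cite{KM3}, where the Fourier coefficients with indefinite index vanish. This is a serious loss when $q>1$. The Kudla--Millson classes occur only in degrees divisible by $q$, and only in the $\mathrm{SL}(q)$-invariant part of the cohomology. The description of the cohomology by cycles due to Bergeron, Millson and Moeglin \cite{BMM} accounts for the full cohomology only in degrees below $m-3$.

The closest earlier result for indefinite subspaces is that of Shi \cite{Sh}. For the Hermitian groups $\UU(p,q)$, $\Sp_{2n}(\R)$ and $\OO^*(2n)$, he showed that the analogues of the first cycle in \eqref{two-cycles} occur in the Fourier coefficients of a vector valued theta series. On the symplectic side, Zharkov \cite{Zh} realized the theta function of a complex torus with an indefinite polarization as a cohomology class.

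\subsection{The case of signature $(r,s)$}
Put $n=r+s$ and $\nu=qr+ps$. Let $\HH_{r,s}=\Sp_{2n}(\R)/\UU(r,s)$. It contains the symmetric matrices $\tau$ whose imaginary part has signature $(r,s)$ as a dense open subset. We write $H^i_{r,s}(\Gamma')$ for its automorphic cohomology of weight $\frac m2$ and level $\Gamma'$, in the spirit of Griffiths and Schmid \cite{GS}; see section~2.2.

A matrix $T\in\mathrm{Sym}_n(F)$ \emph{has signature $(r,s)$} if it does so at the first place and is positive definite at the others. The orthogonal group of $T$ then has its own locally symmetric space $M_T$, of dimension $rs$, and we define a Fourier coefficient
$$c_T:H^i_{r,s}(\Gamma')\longrightarrow H^{i-rs}(M_T,\C).$$
For $s=i=0$ this is the $T$-th coefficient of a holomorphic Siegel modular form.

Let $\ph_f$ be a $\Gamma$-invariant finite combination of characteristic functions of lattice cosets in $V^n$. The tuples $x\in V^n$ with $Q(x)=\frac12((x_i,x_j))=T$, counted with weight $\ph_f(x)$, define a cycle $Z(T)$ in $M\times M_T$. Its components are covered by the spaces $D(U)\times D(U^\perp)$, $U=\operatorname{span}(x)$. Let $C(T)$ be its fiber over a point of $M_T$. When $M_T$ is compact, as it is for $F\neq\Q$, let $B(T)$ be its pushforward to $M$. These are weighted sums of the first and of the second cycle in \eqref{two-cycles}.

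\begin{theo}\label{thmA}
For all $r$, $s$, $j$ and $\ph_f$ there is a theta lift
$$\theta:H_j(M,\C)\longrightarrow H^{\nu-j}_{r,s}(\Gamma')$$
such that, for every $T$ of signature $(r,s)$, the coefficient $c_T(\theta(\gamma))$ is the slant product $[Z(T)]/\gamma$, up to a sign depending only on the degrees. Moreover:
\begin{itemize}
\item[(a)] If $j=\nu-rs$, then $c_T(\theta(\gamma))=\pm\,\gamma\cdot C(T)$.
\item[(b)] If $j=\nu-2rs$ and $M_T$ is compact, then $\int_{M_T}c_T(\theta(\gamma))=\pm\,\gamma\cdot B(T)$.
\item[(c)] If $M$ is compact and $(r,s)=(p,q)$, there is a $\ph_f$ for which $\theta$ is injective in every degree.
\end{itemize}
\end{theo}

For $s=0$, part (a) is the Kudla--Millson theorem for the nonsingular coefficients. Part (b) is the modularity of the Millson--Raghunathan cycles. If $\gamma$ and $\ph_f$ are integral, so are all the $c_T(\theta(\gamma))$, although $\HH_{r,s}$ is not a Hermitian symmetric domain when $rs>0$.

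Our second result identifies the span of the cycles of the first kind. Fix $0<a<p$ and $0<b<q$. An $F$-subspace $W\subset V$ of signature $(a,b)$ gives a cycle $C_W$ of dimension $ab$ in $M$. Its tangent planes lie in the summand of $\bigwedge^{ab}(\C^p\otimes\C^q)$ that corresponds, in the Cauchy decomposition, to the $a\times b$ rectangle. We say that a class in $H_{ab}(M,\C)$ has \emph{type $a\times b$} if it annihilates the harmonic forms with values in the other summands. Each $C_W$ has this type.

\begin{theo}\label{thmB}
Suppose that $F\ne\Q$. Put $n=m-a-b$ and assume that $a>n$, $b>n$ and $m>4n+2$. Then a class in $H_{ab}(M,\C)$ is a linear combination of the cycles $C_W$ if and only if it has type $a\times b$. In particular, the space of such classes is defined over $\Q$.
\end{theo}

The theorems of \cite{BMM} concern rectangles with a full side, that is, $b=q$ or $a=p$. The first new case is $(a,b)=(p-1,q-1)$, in codimension $m-1$.

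Theorem~\ref{thmA} rests on one explicit Schwartz form. It is a Dolbeault cocycle for the whole symplectic group, and on the Siegel parabolic it becomes exactly a Mathai--Quillen Thom form. For the classical form, the relation with Thom forms and superconnections is due to Branchereau \cite{Br} and Garcia \cite{Ga}. The coefficients are then found by the scaling limit that produces the linking numbers in \cite{FK}. Theorem~\ref{thmB} follows the strategy of \cite{BMM} with a different Schwartz form. Through \cite{BMM} it depends on Arthur's classification \cite{Ar}, while Theorem~\ref{thmA} does not. We do not compute the singular coefficients, and we do not determine the span of the $B(T)$.

Section~2 contains the definitions, and sections~3--5 contain the proof of Theorem~\ref{thmA}. After some examples in section~6, we prove Theorem~\ref{thmB} in section~7.

\section{Some machinery}

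All archimedean objects are products over the real places of $F$. At each place other than the first we take $(r,s)=(n,0)$. There the symmetric spaces of $V$ and $T$ are points and our Schwartz form is the Gaussian, so we omit these factors from the notation.

\subsection{Theta series}
Identify $V_\R$ with $\R^{p,q}$, and put $G=\SO_0(p,q)$ and $K=\SO(p)\times\SO(q)$, so that $D=G/K$. The group $\Gamma$ preserves a lattice $L$ and contains $\Gamma(N)=\ker(\OO(L)\to\GL(L/NL))$ for some $N$.

Let $G'$ be the metaplectic cover of $\Sp_{2n}(\R)$. In the Weil representation $\omega$ on the Schwartz space $S(V_\R^n)$, the group $G$ acts linearly, and the Siegel parabolic acts by
$$\omega(\mathbf m(h))f(x)=\det(h)^{m/2}f(xh),\qquad \omega(\mathbf n(u))f(x)=e^{2\pi i\tr(Q(x)u)}f(x),$$
for $h\in\GL_n^+(\R)$ and $u\in\mathrm{Sym}_n(\R)$. The distribution $f\mapsto\sum_x\ph_f(x)f(x)$ is fixed by a lift $\Gamma'\subset G'$ of a torsion free congruence subgroup. Hence
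\begin{equation}\label{theta-map}
f\longmapsto \sum_{x\in V^n}\ph_f(x)\,(\omega(g')f)(g^{-1}x)
\end{equation}
is an equivariant map to functions on $\Gamma\backslash G\times\Gamma'\backslash G'$. These functions have uniform moderate growth in $g'$, locally uniformly in $g$.

\subsection{Automorphic cohomology}
Let $J=\operatorname{diag}(1_r,-1_s)$ and $\tau_0=iJ\in\HH_{r,s}$. Let $\qq\subset\mathfrak{sp}_{2n}(\C)$ be the stabilizer of $\tau_0$. Let $K_0\subset G'$ be the inverse image of $\UU(r)\times\UU(s)$, the common stabilizer of $\tau_0$ and $i1_n$. It is connected. The function
$$e_0(x)=e^{-2\pi\tr(Q(x)J)}$$
is not a Schwartz function in general, but it is an eigenfunction of the differential operators $\omega(X)$, $X\in\qq$. Define the character $\chi$ of weight $\frac m2$ by $\omega(X)e_0=-\chi(X)e_0$.

Let $\mathcal A$ be the space of smooth functions of uniform moderate growth on $\Gamma'\backslash G'$. We set
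$$C^i=\Hom_{K_0}\big(\textstyle\bigwedge^i(\qq/\mathfrak k_0),\mathcal A\otimes\chi\big),\qquad H^i_{r,s}(\Gamma')=H^i(\qq,K_0;\mathcal A\otimes\chi).$$
A cochain is a $\Gamma'$-invariant form of weight $\frac m2$ on $G'/K_0$. The differential is $d$ along the contractible fibers of $G'/K_0\to\HH_{r,s}$ and $\bar\partial$ along the base. For $s=0$ this is the Dolbeault complex of the Siegel modular variety.

\subsection{Fourier coefficients}
For $f\in\mathcal A$, let $f_T$ be its Fourier component satisfying $f_T(\mathbf n(u)g')=e^{2\pi i\tr(Tu)}f_T(g')$, and put
$$f^0_T(h)=\det(h)^{-m/2}\,e^{2\pi\tr(ThJh^t)}\,f_T(\mathbf m(h)),\qquad h\in\GL_n^+(\R).$$
Consider the Lie algebra homomorphism
$$\mathfrak{gl}_n(\R)\to\qq,\qquad A\mapsto\hat A=\begin{pmatrix}A&-i(AJ+JA^t)\\0&-A^t\end{pmatrix}.$$
We have $\chi(\hat A)=-\frac m2\tr A$. Differentiating the definition of $f^0_T$ shows that $f\mapsto f_T^0$ carries the action of $\hat A$ on $\mathcal A\otimes\chi$ to the right derivative by $A$. So restriction of cochains gives a chain map $\Phi\mapsto\Phi_T^0$ from $C^\bullet$ to the de Rham complex of
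$$\mathcal Y=\GL_n^+(\R)/(\SO(r)\times\SO(s)).$$
The forms $\Phi^0_T$ are invariant under the arithmetic group $\Gamma_T=\{\gamma\in\SO_0(T)\mid\mathbf m(\gamma)\in\Gamma'\}$.

Now let $T$ have signature $(r,s)$. Fix a component $P_T$ of $\{h\in\GL_n^+(\R)\mid h^tTh=J\}$. The map $h\mapsto h(0\oplus\R^s)$ identifies $D_T=P_T/(\SO(r)\times\SO(s))$ with the space of negative $s$-planes for $T$. We put $M_T=\Gamma_T\backslash D_T$. Let $E_T\to D_T$ be the oriented vector bundle associated to $P_T$ with fiber $M_{r,s}(\R)$, and map it to $\mathcal Y$ by
$$(h,y)\mapsto h\,\kappa(y),\qquad \kappa(y)=\begin{pmatrix}1&y\\-y^t&1\end{pmatrix}.$$
Note that $\kappa(y)\kappa(y)^t\ge1$ and
\begin{equation}\label{kappa}
\kappa(y)^tJ\kappa(y)=\begin{pmatrix}1-yy^t&2y\\2y^t&y^ty-1\end{pmatrix}.
\end{equation}
Thus the exponential factor in $f_T^0(h\kappa(y))$ is $e^{2\pi(n-2|y|^2)}$, while the other factors and their derivatives grow polynomially in $y$. The fiber integral
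\begin{equation}\label{cT}
c_T(\Phi)=\int_{E_T/D_T}\Phi^0_T\ \in\ A^{i-rs}(M_T),\qquad\Phi\in C^i,
\end{equation}
therefore converges and commutes with the differentials. This defines $c_T$ on $H^i_{r,s}(\Gamma')$. For related Fourier analysis of Dolbeault classes, see Gindikin \cite{Gi} and Carayol \cite{Ca}.

\subsection{Subspaces of $D\times D_T$}
Write an element $\xi$ of $E=V_\R^n=M_{m,n}(\R)$ in blocks $\xi_{11},\xi_{12},\xi_{21},\xi_{22}$ according to $m=p+q$ and $n=r+s$. Put $\xi_+=(\xi_{11},\xi_{22})$ and $\xi_-=(\xi_{12},\xi_{21})$. Then $E=E_+\oplus E_-$, $\dim E_-=\nu$, and
\begin{equation}\label{split}
2\tr(Q(\xi)J)=|\xi_+|^2-|\xi_-|^2 .
\end{equation}
The space $E_-$ defines a homogeneous oriented Euclidean bundle on $D\times\mathcal Y$. Each $x\in V^n$ gives a section of it,
$$\sigma_x(g,h)=(g^{-1}xh)_- .$$

\begin{lem}\label{zeros}
Let $Q(x)=T$ have signature $(r,s)$, and pull $\sigma_x$ back to $D\times E_T$.

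(i) The section $\sigma_x$ is transverse to zero. Its zero set lies in $\{y=0\}=D\times D_T$ and is
$$Z_x=\{(z,w)\mid x(w)\subset z,\ x(w^\perp)\subset z^\perp\}\ \simeq\ D(U)\times D(U^\perp).$$

(ii) Over a compact subset of $D\times D_T$ we have $|\sigma_x|^2\ge c|x|^2+2|y|^2-n$, with $c>0$ independent of $x$ and $y$.
\end{lem}

\begin{proof}
Put $\xi=g^{-1}xh\kappa(y)$, so that $Q(\xi)$ is the matrix \eqref{kappa}. If $\xi_-=0$, then $Q(\xi)$ is block diagonal, and so $y=0$. For $y=0$ the equation $\xi_-=0$ is the one defining $Z_x$.

At a point of $Z_x$, choose orthonormal bases of $\R^p$ and $\R^q$ beginning with the columns of $\xi_{11}/\sqrt2$ and $\xi_{22}/\sqrt2$. In the direction $(Y,\dot y)$, with $Y\in M_{p,q}(\R)$ tangent to $D$, the derivative of $\sigma_x$ is
$$(-Y\xi_{22}+\xi_{11}\dot y,\ -Y^t\xi_{11}-\xi_{22}\dot y^t).$$
Let $Y_{11}$ be the upper left $r\times s$ block of $Y$. Up to the factor $-\sqrt2$ and transposition, the blocks of this derivative are $Y_{11}-\dot y$, $Y_{21}$, $Y_{11}+\dot y$ and $Y_{12}$. So the derivative is surjective.

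By \eqref{kappa} and \eqref{split}, $|\xi_-|^2=\frac12|\xi|^2+2|y|^2-n$. Since $|\xi|\ge|g^{-1}xh|$, this gives (ii).
\end{proof}

The section $\sigma_x$ and the orientation of $E_T$ coorient $Z_x$ in $D\times D_T$, where it has codimension $\nu-rs$. By (ii), the sum
$$Z(T)=\sum_{Q(x)=T}\ph_f(x)\,Z_x$$
is locally finite. The weight $\ph_f$ is right invariant under $\Gamma_T$, since $\mathbf m(\Gamma_T)\subset\Gamma'$. So $Z(T)$ descends to $M\times M_T$ and has a class $[Z(T)]\in H^{\nu-rs}(M\times M_T,\C)$.

\section{The main result}

For a section $\sigma$ of an oriented Euclidean bundle of rank $\nu$, with metric connection $\nabla$ and curvature $(R_{jk})$, let
\begin{equation}\label{MQ}
\mathcal U(\sigma)=c_\nu\int^B\exp\Big(-2\pi|\sigma|^2-4\pi\sum_j\rho_j\nabla\sigma_j-2\pi\sum_{j,k}\rho_j\rho_kR_{jk}\Big).
\end{equation}
Here $\rho_1,\dots,\rho_\nu$ are odd variables anticommuting with one-forms, and $\int^B$ extracts the coefficient of $\rho_1\cdots\rho_\nu$. This is the pullback by $\sigma$ of the Thom form of Mathai and Quillen \cite{MQ}, which is closed. The constant $c_\nu$ makes its fiber integral equal to $1$.

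\begin{theo}\label{main}
There is a cocycle $\ph_{r,s}$ of degree $\nu$ in the relative Lie algebra complex of $(\mathfrak g\oplus\qq,K\times K_0)$, with values in $S(V_\R^n)\otimes\chi$, whose theta series $\Theta$ has the following properties.

(i) For every $T$, and for an invariant metric connection on $D\times\mathcal Y$,
$$\Theta_T^0=\sum_{Q(x)=T}\ph_f(x)\,\mathcal U(\sigma_x).$$

(ii) If $T$ has signature $(r,s)$, the closed form $c_T(\Theta)$ on $M\times M_T$ represents $[Z(T)]$.

(iii) If $T$ is nonsingular of another signature, then $\Theta^0_T$ is exact on $M\times\Gamma_T\backslash\mathcal Y$.
\end{theo}

Here $\Theta$ is the image of $\ph_{r,s}$ under \eqref{theta-map}. It is a sum over $j$ of $j$-forms on $M$ with values in $C^{\nu-j}$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
For a smooth compact $j$-chain $\gamma$, put $\theta(\gamma)=\int_\gamma\Theta\in C^{\nu-j}$. Since $\Theta$ is closed, Stokes' theorem gives
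\begin{equation}\label{stokes}
d\,\theta(\gamma)=\pm\,\theta(\partial\gamma).
\end{equation}
So $\theta$ passes to homology. The operation $c_T$ commutes with integration over $\gamma$. Thus the formula for $c_T(\theta(\gamma))$ is part (ii) of Theorem~\ref{main}, and (a) and (b) are its cases of lowest and highest degree on $M_T$.

For (c), let $x_0\in L^m$ be a basis of $V$ and put $T=Q(x_0)$. Choose an integer $c\geq1$ such that $cL$ lies in the $O_F$-span of $x_0$. Let $\ph_f$ be the characteristic function of $\Gamma x_0+cNL^m$. If $Q(x)=T$ and $\ph_f(x)\neq0$, then $x\in\Gamma\delta x_0$ for an isometry $\delta$ with $\delta x_0\equiv x_0$ modulo $cNL^m$. Then $(\delta-1)L\subset NL$, so that $\delta\in\Gamma(N)$ and $x\in\Gamma x_0$.

Now $Z_{x_0}$ is the graph of the isometry $x_0:D_T\to D$, which conjugates $\Gamma_T$ into $\Gamma$. So $Z(T)$ is the graph of a finite covering $M_T\to M$. Hence $c_T(\theta(\gamma))$ is, up to sign, the pullback to $M_T$ of the Poincar\'e dual of $\gamma$. It vanishes only if $\gamma=0$.
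\end{proof}

For compact $M$, the modularity can be expressed in terms of automorphic forms.

\begin{cor}
If $M$ is compact, the classes $\theta(\gamma)$ are represented by cocycles whose coefficients are automorphic forms on $\Gamma'\backslash G'$. Their infinitesimal character and their $\widetilde\UU(n)$-types lie in finite sets depending only on $p,q,r,s$.
\end{cor}

\begin{proof}
Represent $\theta(\gamma)$ by $\pm\int_M\eta\wedge\Theta$, where $\eta$ is the harmonic form dual to $\gamma$. The coefficients of $\eta$ have the infinitesimal character of the trivial representation. In $\omega$, the center of $U(\mathfrak g')$ acts through the center of $U(\mathfrak g)$ \cite{Ho}. Finally, the construction below shows that $\ph_{r,s}$ takes values in polynomials times the Gaussian, and these are $\widetilde\UU(n)$-finite.
\end{proof}

\section{Proofs}

The form $\ph_{r,s}$ is the restriction of a cocycle for a larger symplectic group. Let $E=E_+\oplus E_-$ be any Euclidean space with $\dim E_-=\nu$, and put
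$$\ph_0=e^{-\pi|\xi|^2},\qquad e_0=e^{-\pi(|\xi_+|^2-|\xi_-|^2)}.$$
The symmetrized quadratic expressions in the $\xi_i$ and $\partial/\partial\xi_i$ form a complex symplectic Lie algebra. Let $\QQ$ be the subalgebra having $e_0$ as an eigenfunction, and write $Xe_0=-\chi(X)e_0$. Let $\KK\subset\QQ$ be the subalgebra that also has $\ph_0$ as an eigenfunction. For $A\in\operatorname{End}(E)$, the operator
$$X_A=e_0\circ\big((A\xi)\cdot\partial+\tfrac12\tr A\big)\circ e_0^{-1}$$
lies in $\QQ$. The key fact is the next proposition, which we prove in section~5.

\begin{prop}\label{universal}
There is a cocycle $\ph\in C^\nu(\QQ,\KK;\C[\xi]\ph_0\otimes\chi)$ with the following property. Let $g$ be a smooth map from a manifold to $\GL(E)$, let $\vartheta=dg\,g^{-1}$, and let $\xi=gx$ for a fixed $x\in E$. Then the pullback of $\ph$ by the $\QQ$-valued one-form $X_\vartheta$, evaluated at $\xi$, is
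$$e_0(\xi)\;\mathcal U(\xi_-).$$
Here the connection is $\nabla=d-\frac12(\vartheta_{--}-\vartheta_{--}^t)$, where $\vartheta_{--}$ is the $\operatorname{End}(E_-)$-block of $\vartheta$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $E=V_\R^n$, split as in section~2.4. By \eqref{split}, the two definitions of $e_0$ agree. So $\omega$ maps $\mathfrak g\oplus\qq$ into $\QQ$ and $\mathfrak k\oplus\mathfrak k_0$ into $\KK$, compatibly with $\chi$. Let $\ph_{r,s}$ be the pullback of $\ph$. It is $K\times K_0$-invariant because this group is connected.

(i) For $Y\in\mathfrak g$ and $A\in\mathfrak{gl}_n(\R)$, the formulas of section~2.1 give $\omega(Y,\hat A)=X_{A'}$, where $A'\xi=-Y\xi+\xi A$. The endomorphism $A'$ is the value at $(Y,A)$ of the form $\vartheta$ attached to the family of linear maps $x\mapsto\xi=g^{-1}xh$. The $T$-th Fourier component of $\Theta$ consists of the terms with $Q(x)=T$, and for these $e_0(\xi)=e^{-2\pi\tr(ThJh^t)}$. By Proposition~\ref{universal}, the term of index $x$ at $(g,\mathbf m(h))$ is
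$$\ph_f(x)\,\det(h)^{m/2}\,e^{-2\pi\tr(ThJh^t)}\;\mathcal U(\sigma_x).$$
This proves (i).

(ii) For $t\ge1$, put
$$u_t=\int_{E_T/D_T}\ \sum_{Q(x)=T}\ph_f(x)\,\mathcal U(t\sigma_x),$$
so that $u_1=c_T(\Theta)$. Over a compact subset of $D\times D_T$, the form $\mathcal U(t\sigma_x)$ and each of its derivatives is bounded by a polynomial in $t$, $|x|$, $|y|$ times $e^{-2\pi t^2|\sigma_x|^2}$. By Lemma~\ref{zeros}(ii), the sum and the integral converge with all derivatives. The same holds when $t$ is treated as a further coordinate. We obtain a closed form on $M\times M_T\times[1,\infty)$ restricting to the $u_t$, so the class of $u_t$ is independent of $t$.

Let $t\to\infty$. Over our compact set, $|\sigma_x|^2\ge c'(1+|x|^2+|y|^2)$ except for finitely many $x$ and bounded $y$. So only these exceptional $x$ and $y$ contribute to the limit. Since $\sigma_x$ is transverse to zero and the Thom form has fiber integral $1$, the form $\mathcal U(t\sigma_x)$ tends to the current of integration over the zero set of $\sigma_x$. Hence $u_t\to Z(T)$ as currents. It follows that $u_1$ and $Z(T)$ have the same pairing with every closed form of compact support, and Poincar\'e duality gives (ii).

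(iii) At a zero of $\sigma_x$, the matrix $h^tTh$ is block diagonal, with a block $\ge0$ of size $r$ and a block $\le0$ of size $s$. So in the present case $\sigma_x$ has no zeros. By \eqref{split}, $|\sigma_x|^2=\frac12|g^{-1}xh|^2-\tr(ThJh^t)$. The argument for (ii), without the fiber integral, now gives a family of cohomologous forms tending to $0$.
\end{proof}

\section{Proof of Proposition~\ref{universal}}

We use the Fock model. For the coordinates of $E_+$, put
$$u_i=\tfrac12\xi_i-\tfrac1{4\pi}\tfrac{\partial}{\partial\xi_i},\qquad \partial_{u_i}=2\pi\xi_i+\tfrac{\partial}{\partial\xi_i},$$
and define $v_j$ and $\partial_{v_j}$ in the same way for $E_-$. Then $\C[\xi]\ph_0=\C[u,v]\ph_0$, and $\partial_u$, $\partial_v$ act as derivatives on $\C[u,v]$. The function $e_0$ is killed by the $\partial_{u_i}$ and the $v_j$. Repeated indices are summed.

The algebra $\KK\simeq\mathfrak{gl}(E_+)_\C\oplus\mathfrak{gl}(E_-)_\C$ is spanned by the $u_i\partial_{u_l}+\frac12\delta_{il}$ and the $v_j\partial_{v_k}+\frac12\delta_{jk}$. It has an invariant complement in $\QQ$, on which $\chi$ vanishes, with general element
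\begin{equation}\label{Omega}
\Omega=A_{ji}v_ju_i+\tfrac12B_{jk}v_jv_k+C_{ji}v_j\partial_{u_i}+N_{ik}\partial_{u_i}\partial_{v_k}+\tfrac12H_{il}\partial_{u_i}\partial_{u_l}.
\end{equation}
Here $B$ and $H$ are symmetric. We regard the entries of $A,B,C,N,H$ as one-forms on $\QQ/\KK$. Define the even elements
$$\alpha_i=\rho_jA_{ji},\qquad\beta_k=\rho_jB_{jk},\qquad\gamma_i=\rho_jC_{ji},$$
and put
\begin{equation}\label{def-phi}
\ph=c_\nu\int^Be^{\Lambda}\,\ph_0,\qquad \Lambda=\alpha\cdot u+\tfrac12\,\beta\cdot v+\tfrac12\,\alpha\cdot\gamma .
\end{equation}

{\bf Invariance.} Let $\KK$ act on $\rho$ as it does on $v$. Then $\Lambda$ is invariant. Write $\tr_\pm$ for the traces on the two factors of $\KK$. The Gaussian has weight $\frac12(\tr_++\tr_-)$, and $\rho_1\cdots\rho_\nu$ has weight $\tr_-$. So $\ph$ has weight $\frac12(\tr_+-\tr_-)$. This is $-\chi$, the weight of $e_0$. Hence $\ph$ is a relative cochain with values in $\C[\xi]\ph_0\otimes\chi$.

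{\bf The cocycle relation.} The differential of a relative cochain is again relative, so we may compute modulo the one-forms dual to $\KK$. The differential is then $d_0+\Omega$, where $d_0\Omega=-\Omega^2$ modulo terms with values in $\KK$. Comparing the coefficients of $v_ju_i$, $v_jv_k$ and $v_j\partial_{u_i}$ gives
$$d_0A_{ji}=0,\qquad d_0B_{jk}=-C_{ji}A_{ki}-C_{ki}A_{ji},\qquad d_0C_{ji}=A_{jl}H_{li}+B_{jk}N_{ik}.$$
Since $d_0$ anticommutes with the $\rho_j$, we get
$$d_0\alpha=0,\qquad d_0\beta=A\gamma-C\alpha,\qquad d_0\gamma=-H\alpha-N\beta,$$
and so
$$d_0\Lambda=\tfrac12\big(v^tA\gamma-v^tC\alpha-\alpha^tH\alpha-\alpha^tN\beta\big).$$
On the other hand, $\partial_u\Lambda=\alpha$ and $\partial_v\Lambda=\frac12\beta$, so that
$$\Omega\,e^\Lambda=\big(v^tAu+\tfrac12v^tBv+v^tC\alpha+\tfrac12\alpha^tN\beta+\tfrac12\alpha^tH\alpha\big)e^\Lambda .$$
Adding the two contributions, we find
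$$(d_0+\Omega)e^\Lambda=\big(v^tAu+\tfrac12v^tBv+\tfrac12v^tA\gamma+\tfrac12v^tC\alpha\big)e^\Lambda=v_j\frac{\partial}{\partial\rho_j}e^\Lambda .$$
The right side has no term in $\rho_1\cdots\rho_\nu$. Thus $\ph$ is closed.

{\bf Comparison with the Thom form.} For an even nilpotent element $t$, we have $e^{tu_i}\ph_0=e^{t\xi_i-t^2/8\pi}\ph_0$, and likewise for $v_j$. Therefore
\begin{equation}\label{schr}
\ph=c_\nu\,\ph_0\int^B\exp\Big(\alpha\cdot\xi_++\tfrac12\beta\cdot\xi_--\frac{\alpha\cdot\alpha}{8\pi}-\frac{\beta\cdot\beta}{32\pi}+\tfrac12\alpha\cdot\gamma\Big).
\end{equation}
Up to a scalar, $X_\vartheta=(\vartheta\xi)_+\cdot\partial_u-4\pi(\vartheta\xi)_-\cdot v$, where $\xi_+=u+\frac1{4\pi}\partial_u$ and $\xi_-=v+\frac1{4\pi}\partial_v$. Put $P=\vartheta_{-+}$ and $P'=\vartheta_{+-}^t$, and let $\Sigma$ be the symmetric part of $\vartheta_{--}$. Comparing with \eqref{Omega}, we see that the pullback by $X_\vartheta$ is the substitution
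$$A=-4\pi P,\qquad B=-8\pi\Sigma,\qquad C=P'-P.$$
The terms $(\rho P)\cdot(\rho P)$ cancel, and the exponent in \eqref{schr} becomes
\begin{equation}\label{exponent}
-4\pi\,\rho\cdot(P\xi_++\Sigma\xi_-)+2\pi\,\rho_j\rho_k\,(\Sigma^2+PP'^{\,t})_{jk}.
\end{equation}
From $d\xi=\vartheta\xi$ we get $\nabla\xi_-=P\xi_++\Sigma\xi_-$. From $d\vartheta=\vartheta\wedge\vartheta$ we get that the curvature $R$ of $\nabla$ is the skew-symmetric part of $-(\Sigma^2+PP'^{\,t})$. So \eqref{exponent} equals $-4\pi\rho\cdot\nabla\xi_--2\pi\rho_j\rho_kR_{jk}$. Since $\ph_0=e_0\,e^{-2\pi|\xi_-|^2}$, comparison with \eqref{MQ} finishes the proof. \qed

\section{Examples}

{\bf Definite subspaces.} On $\mathfrak g$, the forms $B$ and $C$ in \eqref{Omega} vanish. So the component of $\ph_{r,s}$ of degree $\nu$ on $D$ is a multiple of $\prod_j(A_{ji}u_i)\,\ph_0$. For $s=0$ this is the Kudla--Millson form. Take $(r,s)=(1,0)$, $q=2$ and $F=\Q$, and let $S$ be a surface bounded by an $N$-gon. Then $\theta(S)$ is a multiple of the completed series of \cite{FK}, and \eqref{stokes} expresses its $\bar\partial$-derivative as an integral over the $N$-gon. For $(r,s)=(0,1)$, the cycles $Z_x$ are the spaces $D'_x$.

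{\bf Lagrangian cycles.} Let $q=2$, so that $M$ is a component of a Shimura variety of dimension $p$, and let $s=1$. Then $D(U)\times D(U^\perp)$ is a product of real hyperbolic spaces of dimensions $r$ and $p-r$. It is fixed by the antiholomorphic involution that acts by $-1$ on $U$ and by $1$ on $U^\perp$, and so it is Lagrangian. For $F\ne\Q$, Theorem~\ref{thmA}(b) says that the intersection numbers of these cycles with a class in the middle homology $H_p(M)$ are the coefficients of a class in $H^{2r}_{r,1}(\Gamma')$.

{\bf Binary forms.} Let $r=s=1$ and let $T$ be anisotropic, so that $M_T$ is a circle. In a basis in which $T=J$, the imaginary part of $\tau$ runs along the parabola
$$\begin{pmatrix}1-y^2&-2y\\-2y&y^2-1\end{pmatrix},\qquad y\in\R .$$
Thus \eqref{cT} is a Hankel contour integral. In degree $1$ it gives a number, which for a theta lift counts intersections with cycles of type $\SO(p-1,q-1)$. In degree $2$ it gives a one-form on the circle, whose period counts intersections with cycles of type $\SO(1,1)\times\SO(p-1,q-1)$.

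\section{The Hodge type theorem}

We keep the hypotheses of Theorem~\ref{thmB} and put $r=p-a$, $s=q-b$. Then $n=r+s$, $p>2r$ and $q>2s$, and $V$ is anisotropic.

For an $F$-subspace $W\subset V$, choose a point of $D(W^\perp)$, and let $D_W\simeq D(W)$ be the resulting subspace of $D$. Let $\Gamma_W$ be the pointwise stabilizer of $W^\perp$ in $\Gamma$, and put $C_W=\Gamma_W\backslash D_W$. This cycle is compact and orientable, and its class does not depend on the chosen point.

We identify $\mathfrak p=\C^p\otimes\C^q$ with its dual. For $A=A_1\wedge\dots\wedge A_a\in\bigwedge^a\C^p$ and $B=B_1\wedge\dots\wedge B_b\in\bigwedge^b\C^q$, put
$$A\boxtimes B=\bigwedge_{i,k}(A_i\otimes B_k).$$
This is a polynomial of bidegree $(b,a)$ in $(A,B)$, and
\begin{equation}\label{pairing}
\langle A\boxtimes B,A'\boxtimes B'\rangle=\langle A,A'\rangle^b\,\langle B,B'\rangle^a .
\end{equation}
These vectors span the rectangular summand $\mathcal R=S_{(b^a)}(\C^p)\otimes S_{(a^b)}(\C^q)$ of $\bigwedge^{ab}\mathfrak p$. The projection to $\mathcal R$ commutes with the Laplacian. So, by duality, Theorem~\ref{thmB} amounts to the following statement:
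\begin{equation}\label{goal}
\text{\emph{a harmonic form with values in $\mathcal R$ and with zero periods on all $C_W$ vanishes.}}
\end{equation}

\subsection{The representation at infinity}
Let $\tau$ be the $K$-type of highest weight $(b^r,0,\dots,0;\,a^s,0,\dots,0)$.

\begin{lem}\label{classify}
Let $\pi$ be a nontrivial irreducible unitary representation of $G$ with Casimir eigenvalue $0$ and $\Hom_K(\mathcal R,\pi)\neq0$. Then $\pi$ is the Vogan--Zuckerman module $\pi_{r,s}$ with Levi subgroup $\UU(r,s)\times\SO_0(p-2r,q-2s)$. It contains $\tau$, and each of its $K$-types $(\mu;\mu')$ has $\mu_i\ge b$ for $i\le r$ and $\mu'_k\ge a$ for $k\le s$.
\end{lem}

\begin{proof}
By \cite{VZ}, $\pi$ is attached to a $\theta$-stable parabolic subalgebra with nilradical $\mathfrak u$, defined by a nonzero element $(x_i;y_k)$ of the Cartan subalgebra of $\mathfrak k$. Moreover, the $K$-type $(\mu;\mu')=2\rho(\mathfrak u\cap\mathfrak p)$ occurs in $\mathcal R$. Conjugating by $\OO(p)\times\OO(q)$, we may suppose that both sequences $x_i$ and $y_k$ are nonnegative and decreasing. Then $\mu_i$ is the number of eigenvalues $y$ of this element on $\C^q$ with $-x_i<y\le x_i$, and similarly for $\mu'_k$.

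As a $K$-module, $\mathcal R\simeq S_{(b^r)}(\C^p)\otimes S_{(a^s)}(\C^q)$. So $\mu$ has at most $r$ nonzero entries, each at most $b$, and $\mu'$ has at most $s$ nonzero entries, each at most $a$.

Suppose that the largest coordinate occurs $r_1$ times among the $x_i$ and $s_1$ times among the $y_k$. If $r_1>0$, then $q-s_1=\mu_1\le b$, so that $s_1\ge s>0$. In the same way, $s_1>0$ implies $r_1\ge r>0$. Hence both inequalities hold. Since $\mu_i>0$ for $i\le r_1$ and $\mu'_k>0$ for $k\le s_1$, we get $r_1=r$ and $s_1=s$.

Suppose that another coordinate is nonzero, and that the largest such is $x_{r+1}$. Then $\mu_{r+1}\ge\frac12(q-2s)>0$, which is impossible. The same argument applies to $y_{s+1}$. This determines the parabolic subalgebra. Its $K$-conjugacy class is stable under $\OO(p)\times\OO(q)$, because $p>2r$ and $q>2s$.

Finally, the $K$-types of $\pi$ are obtained from $\tau$ by adding roots of $\mathfrak u\cap\mathfrak p$ \cite{VZ}. These roots are nonnegative in the coordinates $i\le r$ and $k\le s$.
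\end{proof}

\subsection{A closed Schwartz form}
In the Fock model of $S(V_\R^n)$, the variables form vectors $z'_1,\dots,z'_n\in\C^p$ and $z''_1,\dots,z''_n\in\C^q$. The basis element of $\mathfrak p$ with index $(\alpha,\beta)$ acts by a linear combination of
\begin{equation}\label{p-action}
\sum_tz'_{\alpha t}z''_{\beta t}\qquad\text{and}\qquad\sum_t\frac{\partial^2}{\partial z'_{\alpha t}\partial z''_{\beta t}},
\end{equation}
with coefficients independent of $(\alpha,\beta)$. Using the complex linear Hodge star, put
$$\psi=*(z'_1\wedge\dots\wedge z'_r)\boxtimes*(z''_{r+1}\wedge\dots\wedge z''_n),\qquad \ph^\flat=*\psi .$$
The polynomial $\psi$ is $K$-equivariant and takes values in $\mathcal R$. So $\ph^\flat$ is a $G$-invariant Schwartz form on $D$ of degree $pq-ab$.

\begin{lem}\label{flat}
The form $\ph^\flat$ is closed. The coefficients of $\psi$ along the summand $\tau\subset\mathcal R$ span a copy of $\tau$ in the joint harmonics, of degree $rb+sa$.
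\end{lem}

\begin{proof}
There is no $t$ for which $\psi$ involves both $z'_t$ and $z''_t$, so the second operator in \eqref{p-action} kills it. The first operator contributes to $d\ph^\flat$ a multiple of $*\sum_t\iota(z'_t\otimes z''_t)\psi$. Each contraction vanishes: for $t\le r$ the vector $z'_t$ is orthogonal to the first factor of $\psi$, and for $t>r$ the vector $z''_t$ is orthogonal to the second.

Let $e_1,\dots,e_r\in\C^p$ and $f_1,\dots,f_s\in\C^q$ be the first isotropic weight vectors. Then $*(e_1\wedge\dots\wedge e_r)\boxtimes*(f_1\wedge\dots\wedge f_s)$ is a highest weight vector for $\tau$. By \eqref{pairing}, its pairing with $\psi$ is
$$\det\big(\langle z'_i,e_j\rangle\big)^b\,\det\big(\langle z''_{r+k},f_l\rangle\big)^a .$$
This nonzero polynomial is killed by the second operator in \eqref{p-action}. It is also killed by all the $\OO(p)$- and $\OO(q)$-invariant Laplacians, since the $e_j$ and the $f_l$ span isotropic subspaces. So it is a joint harmonic.
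\end{proof}

The next lemma is a form of the Thom lemma of \cite{KM2}.

\begin{lem}\label{thom}
Let $\Phi$ be a closed $G$-invariant Schwartz form of degree $pq-ab$, and let $\eta$ be a closed form on $M$ with values in $\mathcal R$. Let $x\in V^n$ have rank $n$, and put $W=x^\perp$. Then $\int_{\Gamma_W\backslash D}\eta\wedge\Phi(x)$ is a multiple of $\int_{C_W}\eta$ if $W$ has signature $(a,b)$, and is zero otherwise.
\end{lem}

\begin{proof}
The orbit $Gx$ is closed. The function $x'\mapsto\min\{\|g_1\|\mid g_1x'=x\}$ on it is semialgebraic and locally bounded, hence of polynomial growth. Since the stabilizer of $x$ preserves $D_W$, it follows that $|g^{-1}x|$ grows at least exponentially with the distance from $gK$ to $D_W$. So $\Phi(x)$ decays faster than any exponential in this distance.

Let $i:C_W\to\Gamma_W\backslash D$ be the inclusion and let $\mathrm{pr}$ be the nearest point projection. The geodesic retraction onto $C_W$ gives $\eta-\mathrm{pr}^*i^*\eta=d\beta$, with $\beta$ of at most linear growth. Volumes grow at most exponentially, so Stokes' theorem shows that our integral is
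$$\pm\int_{C_W}i^*\eta\wedge\mathrm{pr}_*\Phi(x).$$
If $W$ has signature $(a,b)$, then $\mathrm{pr}_*\Phi(x)$ is a closed $0$-form, that is, a constant. Otherwise $W$ has signature $(a',b')$ with $a'<a$ or $b'<b$, because $\dim W=a+b$. Then every $A\boxtimes B$ restricts to zero on $\R^{a'}\otimes\R^{b'}$, and so $i^*\eta=0$.
\end{proof}

\subsection{First occurrence}
We use the following known results.

{\bf (1)} (Arthur \cite{Ar}; for groups that are not quasi-split see \cite{BMM} and the summary in \cite[\S3]{BLMM}.) An irreducible cuspidal representation $\pi$ of $\SO(V)(\A)$ has a parameter $\Psi=\boxplus_j\,\mu_j\boxtimes R_{c_j}$. Here $\mu_j$ is a self-dual unitary cuspidal representation of $\GL_{d_j}$, $R_c$ is the irreducible $c$-dimensional representation of $\mathrm{SL}_2$, and $\sum d_jc_j\le m$. At a real place, the largest Langlands exponent of $\pi$ is at most that of $\Psi$. The latter is less than $\frac12\max c_j$, by the Jacquet--Shalika bound.

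{\bf (2)} (\cite[Theorem~4.2]{BMM}, based on work of Moeglin and of Ginzburg, Jiang and Soudry.) Suppose that $\pi$ has regular infinitesimal character, and that $\Psi$ contains $\epsilon\boxtimes R_c$ with $\epsilon$ a quadratic character and $3c>m-1$. Then a twist of $\pi$ by a quadratic automorphic character is a theta lift from genus $\frac12(m-c-1)$.

{\bf (3)} (Howe \cite[\S\S3--4]{Ho}; see \cite[Proposition~4]{Pa} for the joint harmonics.) An $\OO(p)\times\OO(q)$-type in the Fock space of genus $n$ is given by two Young diagrams with at most $n$ rows each. Its degree is the total number of boxes. It occurs in the joint harmonics only if the two diagrams together have at most $n$ rows, and its isotypic space there is then irreducible under $\OO(p)\times\OO(q)\times\widetilde\UU(n)$. Let $\pi$ be an irreducible quotient of the Fock space, and let $\sigma$ be a type of minimal degree in $\pi$. Then $\sigma$ occurs in the joint harmonics, and these harmonics generate, under $\mathfrak g'$, the $\sigma$-isotypic part of the largest $\pi$-isotypic quotient.

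Write $[\OO(V)]=\OO(V)(F)\backslash\OO(V)(\A)$. This space is compact.

\begin{prop}\label{occurrence}
Let $\Pi\ne0$ be a closed invariant subspace of $L^2([\OO(V)])$ that is $\pi_{r,s}$-isotypic under $G$ and fixed by $\SO(m)$ at the other real places. Suppose that $\Pi$ is stable under twists by quadratic automorphic characters.

(i) The theta lift of $\Pi$ vanishes in every genus $n'<n$.

(ii) There are a smooth $K$-equivariant function $f:[\OO(V)]\to\mathcal R$ with coefficients in $\Pi$, and a finite Schwartz function $\ph_f$, such that
$$I(g')=\int_{[\OO(V)]}\big\langle f(g),\theta(g',g;\psi\otimes\ph_f)\big\rangle\,dg$$
is not identically zero.
\end{prop}

\begin{proof}
By Lemma~\ref{classify}, the two diagrams of any type in $\Pi$ have together at least $r+s=n$ rows. So no such type is a joint harmonic in genus $n'<n$, and (3) gives (i).

Let $\pi$ be an irreducible constituent of the restriction of $\Pi$ to $\SO(V)$. By \cite[Theorem~6.16]{VZ}, the noncompact factor $\SO_0(p-2r,q-2s)$ of the Levi subgroup gives $\pi_{r,s}$ the exponent $\frac12(m-2n)-1$. By (1), some $c_j$ satisfies
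$$c_j\ \ge\ m-2n-1\ >\ \tfrac m2 .$$
Then $d_j=1$, and (2) applies, with genus at most $n$. An integral over $[\SO(V)]$ is a sum of integrals over $[\OO(V)]$ twisted by sign characters, and $\Pi$ is stable under twists. So some irreducible $\pi^+\subset\Pi$ has a nonzero theta lift in genus at most $n$. By (i), this genus is $n$.

The two $\OO(p)$-types extending $(b^r,0,\dots,0)$ have $r$ and $p-r=a$ rows. Since $a>n$, only the first occurs in the Fock space. The same holds for $\OO(q)$. So the type of $\pi^+$ extending $\tau$ is the one in Lemma~\ref{flat}. Its degree $rb+sa$ is minimal, by Lemma~\ref{classify}. At the other real places $\pi^+$ is trivial, since the determinant character has $m>n$ rows, and the corresponding joint harmonic is the Gaussian.

By (3), the theta lift of $\pi^+$ remains nonzero when the Schwartz function at infinity is confined to these joint harmonics. By equivariance under $\widetilde\UU(n)$, it may be confined further to the copy of $\tau$ in Lemma~\ref{flat}. This copy therefore pairs nontrivially with a copy of $\tau$ in $\pi^+$. Let $f$ be the equivariant function with values in $\tau\subset\mathcal R$ defined by the latter. The pairing is $K$-invariant, so Schur's lemma gives $I\neq0$.
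\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Let $\mathcal H$ be the space of smooth $K$-equivariant functions $f:[\OO(V)]\to\mathcal R$ that are killed by the Casimir operator and fixed by $\SO(m)$ at the other real places. For $h\in\OO(V)(\A_f)$, the function $g\mapsto f(gh)$ on $G$ is a harmonic form $\eta_{f,h}$ on a congruence quotient of $D$. These forms determine $f$.

Let $\mathcal H_0$ consist of those $f$ for which every $\eta_{f,h}$ has zero periods on all the $C_W$ with $W$ of signature $(a,b)$. A counterexample to \eqref{goal}, extended by zero to the other components, gives a nonzero element of $\mathcal H_0$. So we must show that $\mathcal H_0=0$.

The space $\mathcal H_0$ is stable under $\OO(V)(\A_f)$ and under twists by quadratic characters. It is also stable under the component group at infinity, because $\OO(V)(F)$ meets every component and permutes the subspaces $W$.

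By Lemma~\ref{classify}, $\mathcal H$ is the sum of a $G$-invariant part and a $\pi_{r,s}$-isotypic part. By strong approximation, the first is exactly the part fixed by $\operatorname{Spin}(V)(\A_f)$. Since $\mathcal H$ is semisimple under $\OO(V)(\A_f)$, the subspace $\mathcal H_0$ splits accordingly.

A nonzero $K$-invariant vector in $\mathcal R$ pairs nontrivially with some $A\boxtimes B$ with $A$ and $B$ real of length one. It then does so with all of them, as $K$ permutes them transitively. So a nonzero invariant form with values in $\mathcal R$ has nonzero periods, and $\mathcal H_0$ is $\pi_{r,s}$-isotypic.

The only $K$-type that $\pi_{r,s}$ shares with $\bigwedge^\bullet\mathfrak p$ is $\tau$ \cite{VZ}, and $\tau$ occurs once in $\mathcal R$. Thus $\mathcal H_0$ is a subspace of the multiplicity space of $\pi_{r,s}$ in $L^2([\OO(V)])$. Let $\Pi$ be the closed invariant subspace generated by the coefficients of $\mathcal H_0$. The stability properties above show that every $f\in\mathcal H$ with coefficients in $\Pi$ lies in $\mathcal H_0$.

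Suppose that $\mathcal H_0\ne0$. Then Proposition~\ref{occurrence} gives $f\in\mathcal H_0$ with $I\ne0$. Consider the Fourier coefficient $I_T(g')$.

Suppose first that $T$ is singular. Since $V$ is anisotropic, every $x$ with $Q(x)=T$ kills the kernel of $T$. After a change of basis, all such $x$ have the form $(x',0)$. So $I_T(g')$ is a Fourier coefficient of a theta lift of $\Pi$ in genus $n-1$. It vanishes by Proposition~\ref{occurrence}(i).

Suppose next that $T$ is nonsingular. Unfolding expresses $I_T(g')$ as a linear combination of integrals
$$\int_{\Gamma_W\backslash D}\eta_{f,h}\wedge\big(\omega(g'_\infty)\ph^\flat\big)(x),\qquad Q(x)=T,\quad W=x^\perp,$$
for various $h$ and congruence groups $\Gamma$. The form $\omega(g'_\infty)\ph^\flat$ is $G$-invariant, and it is closed by Lemma~\ref{flat}. Each integral vanishes by Lemma~\ref{thom}, since $f\in\mathcal H_0$.

Hence $I=0$, a contradiction. This proves \eqref{goal} and the theorem. \qed

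\end{document}
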